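# Consistently, B(H) has nontrivial commutant in every ultrapower

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kirchberg asked whether the commutant of $B(H)$ in its norm ultrapower is trivial. Farah, Phillips and Steprāns showed that under CH the answer depends on the ultrafilter, and asked whether ZFC alone provides an ultrafilter with trivial commutant. We prove that it does not. In our model the commutant of $B(X)$ is nontrivial for every nonprincipal ultrafilter on $\omega$ and every infinite-dimensional separable reflexive space $X$ with the bounded compact approximation property. The same model has no ordinal ultrafilters, which answers a question of Baumgartner and Shelah. We also determine in ZFC exactly which ultrafilters give a trivial commutant for $B(L^p)$, $1<p<\infty$.

## 1. Introduction

Scalars are complex, $H=\ell^2$, and *ultrafilter* means nonprincipal ultrafilter on $\omega=\{0,1,\dots\}$. For a unital Banach algebra $\mathcal A$ with norm ultrapower $\mathcal A^U$, put $F_U(\mathcal A)=\mathcal A'\cap\mathcal A^U$.

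Following [FPS], call $U$ **flat** if there are nonincreasing functions $h_n:\omega\to[0,1]$ with $h_n(0)=1$ and $\lim_j h_n(j)=0$ such that
$$\lim_{n\to U}\|h_n-h_n\circ f\|_\infty=0\quad\text{for every strictly increasing }f:\omega\to\omega .$$

### Previous results

Kirchberg proved that $F_U(B(H)/K(H))=\mathbb C$ and asked whether $F_U(B(H))=\mathbb C$ [Ki, Corollary 2.21, Question 2.22]. The following is known.

- Farah, Phillips and Steprāns [FPS] proved that $F_U(B(H))$ is trivial for selective $U$ and nontrivial for flat $U$. Selective ultrafilters exist under CH, and flat ones exist in ZFC. Steprāns extended triviality to P-points (see [CZ]).
- Boedihardjo [Bo] proved, for $1<p<\infty$, that $F_U(B(L^p))$ is trivial for selective $U$ and nontrivial for a specially constructed $U$.
- Chetcuti and Zamora-Avilés [CZ] proved that $F_U(B(H))\ne\mathbb C$ if and only if $U$ is flat, and found further sufficient conditions for non-flatness.

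These results leave open the following problem, posed in [FPS] and restated in [CZ].

**Problem 1.** Does ZFC prove that $F_U(B(H))=\mathbb C$ for some ultrafilter $U$?

Our solution also settles an older problem. For $\alpha<\omega_1$, Baumgartner [Ba] calls $U$ a *$J_\alpha$-ultrafilter* if every map $\omega\to\omega_1$ sends some member of $U$ to a set of order type less than $\alpha$. An *ordinal ultrafilter* is a $J_\alpha$-ultrafilter for some $\alpha<\omega_1$.

**Problem 2** ([Ba]; [Sh2, Question 3.12]; [St, Problem 3.11]). Is it consistent that there are no $J_\alpha$-ultrafilters?

For $\alpha\le\omega^\omega$, this follows from results of Baumgartner [Ba] and Starosolski [St] together with Shelah's model without P-points. Related consistency results are the absence of nowhere dense ultrafilters [Sh1] and of ultrafilters that are not Tukey top [CaZ]. I know of no previous solution of Problem 1, or of Problem 2 for all countable $\alpha$.

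### New results

**Theorem A.** If ZFC is consistent, then it is consistent that $2^{\aleph_0}=\aleph_2$ and every ultrafilter $U$ has the following properties.

1. $U$ is flat.
2. $F_U(B(X))\neq\mathbb C$ for every infinite-dimensional separable reflexive Banach space $X$ with the bounded compact approximation property. In particular, $F_U(B(H))\ne\mathbb C$.
3. $U$ is not an ordinal ultrafilter.

The approximation property in (2) means that some bounded sequence of compact operators converges strongly to the identity.

**Theorem B (ZFC).** Let $1<p<\infty$ and let $U$ be any ultrafilter.

1. $F_U(B(L^p)/K(L^p))=\mathbb C$.
2. $F_U(B(L^p))\ne\mathbb C$ if and only if $U$ is flat.

Theorem B is new for $p\neq2$. Combining the two theorems with the CH result of [FPS] gives:

**Corollary C.** For $1<p<\infty$, the statements "$F_U(B(L^p))=\mathbb C$ for some ultrafilter $U$" are all equivalent. They are independent of ZFC, if ZFC is consistent.

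### Method

We start from two devices in [Bo]. The main idea there is to realize rank-one operators on the Calkin representation space by series $\sum e_i\otimes x_i^*$ of block vectors [Bo, §6]. Selectivity is used to extract the blocks. In Section 2 we make a single such series test countably many operators at once. This removes the hypothesis on $U$ and reduces the commutant problem to flatness.

The second device is to build central elements from averages of an approximate identity, indexed by rational probability measures [Bo, Lemma 7.6]. In Section 3 we show that the ultrafilter built there can be replaced by a transfinitely iterated Fréchet filter.

Sections 4–6 give a model in which every ultrafilter can be mapped onto an extension of every such filter. The poset is a reformulation of Shelah's poset from [Sh1]. The new point is a dichotomy: either the ultrapower $\omega^\omega/U$ already has the lower bounds we need, or this poset adds them.

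## 2. Proof of Theorem B

Let $1/p+1/q=1$. Taking adjoints, we may assume $p\ge2$. Realize $L^p$ on $\Omega=\{-1,1\}^\omega$ with the uniform product measure, and pair it bilinearly with $L^q$.

Let $E_j$ be the conditional expectation onto the coordinates $t_0,\dots,t_{j-1}$. The $E_j$ are finite-rank contractions converging strongly to $I$ on both $L^p$ and $L^q$. Hence $\|K(I-E_j)\|\to0$ for compact $K$.

If $j_0<j_1<\cdots$ and $\Delta_k=E_{j_{k+1}}-E_{j_k}$, then
$$\Big(\sum_k\|\Delta_kx\|_p^p\Big)^{1/p}\le2\|x\|_p. \tag{1}$$
This follows by Riesz–Thorin interpolation: the map $x\mapsto(\Delta_kx)_k$ from $L^r(\Omega)$ to $L^r(\Omega\times\omega)$ has norm at most $1$ for $r=2$ and at most $2$ for $r=\infty$.

Write $\|T\|_e$ for the distance from $T$ to the compact operators.

**Proposition 2.1.** For every sequence $(T_n)$ in $B(L^p)$ there are an operator $A$ with $\|A\|\le4$ and scalars $\lambda_n$ with $|\lambda_n|\le\|T_n\|$ such that
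$$\|T_n-\lambda_nI\|_e\le4\|[A,T_n]\|_e\quad\text{for all }n.$$

*Proof.* Choose disjointly supported unit vectors $e_i\in L^p$ and biorthogonal unit vectors $e_i^*\in L^q$. After passing to a diagonal subsequence, $\lambda_n=\lim_i\langle T_ne_i,e_i^*\rangle$ exists for every $n$. Put $S_n=T_n-\lambda_nI$ and $d_n=\|S_n\|_e$. Let $\nu:\omega\to\omega$ take every value infinitely often.

We have $\|(I-E_j)S_n(I-E_j)\|\ge d_n$ for all $j$. Also $E_{j'}-E_j\to I-E_j$ strongly on $L^p$ and $L^q$ as $j'\to\infty$. So we can recursively choose $j_0<j_1<\cdots$ and vectors $x_i\in\Delta_iL^p$, $x_i^*\in\Delta_iL^q$ of norm at most $2$ with
$$|\langle S_{\nu(i)}x_i,x_i^*\rangle|\ge d_{\nu(i)}/2.$$
Define
$$Ax=\sum_i\langle x,x_i^*\rangle e_i.$$
Since $|\langle x,x_i^*\rangle|\le2\|\Delta_ix\|$, inequality (1) shows that the series converges and $\|A\|\le4$. By biorthogonality,
$$\langle[A,T_n]x_i,e_i^*\rangle=\langle S_nx_i,x_i^*\rangle-\langle x_i,x_i^*\rangle\langle S_ne_i,e_i^*\rangle .$$
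For fixed $n$, the last term tends to $0$. Considering those $i$ with $\nu(i)=n$ gives $\limsup_i\|[A,T_n]x_i\|\ge d_n/2$. The sequence $(x_i)$ is weakly null and bounded by $2$, so this limsup is at most $2\|[A,T_n]\|_e$. ∎

**Proof of B(1).** Lift an element of the commutant to a bounded sequence $(T_n)$ and apply the proposition. Since $\lim_U\|[A,T_n]\|_e=0$, the element equals the scalar $\lim_U\lambda_n$. ∎

**Proof of B(2).** Suppose $(T_n)$ represents a nonscalar element of $F_U(B(L^p))$. By B(1), after subtracting a scalar and changing representatives, we may assume that every $T_n$ is compact and $\delta=\lim_U\|T_n\|>0$. The function
$$g_n(j)=\|T_n|_{\ker E_j}\|$$
is nonincreasing in $j$ and tends to $0$.

For strictly increasing $f$, the isometry $(R_fx)(t)=x(t_{f(0)},t_{f(1)},\dots)$ satisfies $E_{f(j)}R_f=R_fE_j$. It therefore maps $\ker E_j$ into $\ker E_{f(j)}$, and so
$$0\le g_n(j)-g_n(f(j))\le\|[T_n,R_f]\|.$$
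Similarly, the isometry $(Rx)(t)=t_0\,x(t_1,t_2,\dots)$ has range in $\ker E_0$, so $0\le\|T_n\|-g_n(0)\le\|[T_n,R]\|$. Thus $\lim_Ug_n(0)=\delta$. Put $h_n=g_n/g_n(0)$ if $g_n(0)>\delta/2$, and $h_n=1_{\{0\}}$ otherwise. These functions witness flatness.

Conversely, let $(h_n)$ witness flatness. Define probability measures $\mu_n$ on $\omega$ and compact contractions $K_n$ by
$$\mu_n(j)=h_n(j)-h_n(j+1),\qquad K_n=\sum_j\mu_n(j)E_j.$$
Since $K_n1=1$, we have $\|K_n-\lambda I\|\ge\max(|\lambda|,|1-\lambda|)\ge1/2$ for every scalar $\lambda$. It remains to prove that $(K_n)$ represents an element of the commutant.

Fix $T$ with $\|T\|\le1$, and $\varepsilon>0$. The operators $[E_j,T]$ are compact and tend strongly to $0$. Choose $0=j_0<j_1<\cdots$ recursively so that for $k\ge1$,
$$\|[E_j,T]E_{j_{k-1}}\|\le\varepsilon\ \ (j\ge j_k),\qquad \|[E_j,T](I-E_{j_k})\|\le\varepsilon\ \ (j<j_{k-1}).$$
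For $k\ge1$, $j\in I_k=[j_k,j_{k+1})$ and $\|x\|\le1$, it follows that
$$\|[E_j,T]x\|\le2\varepsilon+2\big(\|\Delta_{k-1}x\|+\|\Delta_kx\|+\|\Delta_{k+1}x\|\big).$$
Put $\eta_n=\sup_k\mu_n(I_k)$, so that $(\sum_k\mu_n(I_k)^q)^{1/q}\le\eta_n^{1/p}$. Hölder's inequality and (1) give
$$\|[K_n,T]\|\le2\eta_n+2\varepsilon+12\eta_n^{1/p}.$$
With $f(i)=j_{i+1}$ we have $f(j_k)\ge j_{k+1}$, and hence $\eta_n\le\|h_n-h_n\circ f\|_\infty\to0$ along $U$. As $\varepsilon$ was arbitrary, $\lim_U\|[K_n,T]\|=0$. ∎

## 3. Iterated Fréchet filters

For filters $\mathcal F_n$ on a nonempty countable set $D$, let
$$\lim_n\mathcal F_n=\{A\subseteq D:A\in\mathcal F_n\text{ for all but finitely many }n\}.$$
Let $\mathfrak S(D)$ be the smallest class of filters that contains the point filters $\{A:d\in A\}$, $d\in D$, and is closed under this operation.

If $\mathcal G\in\mathfrak S(C)$ and $\mathcal F_c\in\mathfrak S(D)$ for each $c\in C$, then
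$$\{A\subseteq D:\{c:A\in\mathcal F_c\}\in\mathcal G\}\in\mathfrak S(D). \tag{2}$$
Indeed, this is clear for point filters $\mathcal G$, and the construction commutes with $\lim_n$ in the variable $\mathcal G$. In particular, these classes are closed under taking images by maps $C\to D$.

Consider the following principle.

> **(S)** For every $\mathcal F\in\mathfrak S(D)$ and every ultrafilter $U$ there is $\varphi:\omega\to D$ such that $\varphi^{-1}(A)\in U$ for all $A\in\mathcal F$.

In this section we derive (1)–(3) of Theorem A from (S).

A *hereditary family* is a nonempty family $\mathcal H$ of finite subsets of $\omega$ that is closed under subsets. It is *well-founded* if no infinite set has all its finite subsets in $\mathcal H$. Its *rank* is then its rank as a tree under end-extension. If $\{j\}\in\mathcal H$, the hereditary family
$$\mathcal H_j=\{t\subseteq(j,\infty):\{j\}\cup t\in\mathcal H\}$$
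has smaller rank than $\mathcal H$.

Let $\mathcal P$ be the countable set of finitely supported probability measures on $\omega$ with rational weights. Put $\|\mu\|_{\mathcal H}=\sup_{t\in\mathcal H}\mu(t)$. The next lemma is a filter version of the repeated averages construction of [AMT].

**Lemma 3.1.** For each $\alpha<\omega_1$ there is $\mathcal F_\alpha\in\mathfrak S(\mathcal P)$ along which $\min\operatorname{supp}\mu\to\infty$ and $\|\mu\|_{\mathcal H}\to0$ for every well-founded hereditary $\mathcal H$ of rank at most $\alpha$.

*Proof.* For $\alpha=0$ the only family is $\{\emptyset\}$, and we take the limit of the point filters at the Dirac measures $\delta_n$.

For $\alpha>0$, choose $\alpha_n<\alpha$ such that each $\beta<\alpha$ is at most $\alpha_n$ for all large $n$. Then $\mathcal G=\lim_n\mathcal F_{\alpha_n}$ has the required properties for all families of rank less than $\alpha$. Write $\forall^{\mathcal G}\mu$ for "for all $\mu$ in some member of $\mathcal G$". For $r\ge1$ let
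$$\mathcal G_r=\Big\{A\subseteq\mathcal P:\ \forall^{\mathcal G}\mu_1\cdots\forall^{\mathcal G}\mu_r\ \ \tfrac1r(\mu_1+\dots+\mu_r)\in A\Big\}.$$
Repeated use of (2) shows that $\mathcal G_r\in\mathfrak S(\mathcal P)$.

Fix $\mathcal H$ of rank at most $\alpha$. Given $\mu_1,\dots,\mu_{l-1}$, the set of $\mu_l$ with the following two properties belongs to $\mathcal G$:

- the support of $\mu_l$ lies above $r$ and above the earlier supports;
- $\|\mu_l\|_{\mathcal H_j}\le1/r$ for each of the finitely many $j$ in the earlier supports with $\{j\}\in\mathcal H$.

Let $\mu$ be the average of such a sequence $\mu_1,\dots,\mu_r$. Take a nonempty $t\in\mathcal H$ contained in $\operatorname{supp}\mu$, and let $j=\min t\in\operatorname{supp}\mu_i$. Then $\mu_l(t)=0$ for $l<i$, while $\mu_l(t)=\mu_l(t\setminus\{j\})\le1/r$ for $l>i$. So $\mu(t)\le2/r$. By heredity,
$$\{\mu:\min\operatorname{supp}\mu>r,\ \|\mu\|_{\mathcal H}\le2/r\}\in\mathcal G_r .$$
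Thus $\mathcal F_\alpha=\lim_r\mathcal G_r$ works. ∎

Now assume (S) and fix an ultrafilter $U$. By Lemma 3.1, for each $\alpha<\omega_1$ there is a sequence $(\mu_n)$ in $\mathcal P$ such that
$$\lim_{n\to U}\min\operatorname{supp}\mu_n=\infty,\qquad\lim_{n\to U}\|\mu_n\|_{\mathcal H}=0\quad\text{whenever }\operatorname{rank}\mathcal H\le\alpha. \tag{3}$$

**Proof of A(1) from (S).** Use (3) with $\alpha=\omega$, and put $h_n(j)=\mu_n([j,\infty))$. For strictly increasing $f$, let $\mathcal H$ consist of all subsets of the intervals $[j,f(j)]$. Each $\mathcal H_j$ is finite, so $\mathcal H$ is well-founded of rank at most $\omega$. Since $\|h_n-h_n\circ f\|_\infty\le\|\mu_n\|_{\mathcal H}$, the ultrafilter $U$ is flat. ∎

**Proof of A(2) from (S).** Let $K_j$ be compact operators on $X$ with $\|K_j\|\le C$ and $K_j\to I$ strongly. Let $Y$ be the product of the closed unit balls of $X$ and $X^*$ with their weak topologies. It is compact. For $\|T\|\le1$ and $k\ge1$, define the hereditary family
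$$\mathcal H(T,k)=\{t\text{ finite}:\ \exists(x,x^*)\in Y\ \ \forall j\in t\ \ |x^*([K_j,T]x)|>1/k\}.$$

This family is well-founded. Indeed, the sets
$$Y_j=\{(x,x^*)\in Y:|x^*([K_j,T]x)|\ge1/k\}$$
are closed, because compact operators are weak-to-norm continuous on bounded sets. If all finite subsets of an infinite set $L$ belonged to $\mathcal H(T,k)$, compactness would give a point $(x,x^*)\in\bigcap_{j\in L}Y_j$. This contradicts $\|[K_j,T]x\|\to0$.

The unit ball of $B(X)$ is Polish in the strong operator topology, and $\{T:t\in\mathcal H(T,k)\}$ is open for each $t$ and $k$. So $(T,k)\mapsto\mathcal H(T,k)$ is Borel, and its range is an analytic set of well-founded trees. By the boundedness theorem [Ke, Theorem 31.2], the ranks in such a set are bounded by some $\alpha<\omega_1$.

Take $(\mu_n)$ as in (3) for this $\alpha$, and put $u_n=\sum_j\mu_n(j)K_j$. For $(x,x^*)\in Y$, the set of $j\in\operatorname{supp}\mu_n$ with $|x^*([K_j,T]x)|>1/k$ belongs to $\mathcal H(T,k)$. Hence
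$$\|[u_n,T]\|\le1/k+2C\|\mu_n\|_{\mathcal H(T,k)}.$$
So $(u_n)$ represents an element of $F_U(B(X))$. By (3), $\lim_U\|u_nx-x\|=0$ for every $x$, so the only scalar it could equal is $1$. But $u_n$ is compact, so $\|u_n-I\|\ge1$. ∎

**Proof of A(3) from (S).** We claim that for every well-ordered set $D$ of type $\omega^\beta$, $\beta<\omega_1$, some $\mathcal F\in\mathfrak S(D)$ contains the complements of all subsets of smaller order type.

For $\beta=0$, take the point filter. For $\beta>0$, split $D$ into consecutive intervals $D_n$ of types $\omega^{\beta_n}$, where $(\beta_n)$ is nondecreasing and $\sup_n(\beta_n+1)=\beta$. Let $\mathcal F_n$ be the filter given inductively on $D_n$, regarded as a filter on $D$. Every infinite subsum of $\sum_n\omega^{\beta_n}$ equals $\omega^\beta$. So if $B\subseteq D$ has type less than $\omega^\beta$, then $B\cap D_n$ has type less than $\omega^{\beta_n}$ for all large $n$. Thus $\mathcal F=\lim_n\mathcal F_n$ proves the claim.

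Apply (S) to this filter on $D=\omega^\beta$, obtaining $\varphi$. For $A\in U$, the set $\varphi^{-1}(D\setminus\varphi[A])$ is disjoint from $A$, so $D\setminus\varphi[A]\notin\mathcal F$. Hence $\varphi[A]$ has order type $\omega^\beta$ for every $A\in U$. Since $\beta<\omega_1$ was arbitrary, $U$ is not an ordinal ultrafilter. ∎

## 4. Lower bounds in ultrapowers of ω

Call $a\in\omega^\omega$ **$U$-unbounded** if $\lim_Ua=\infty$. Write $a<_Ub$ if $\{m:a(m)<b(m)\}\in U$, and define $\le_U$ likewise. Recall that $\mathfrak d=\aleph_1$ means that some family of $\aleph_1$ functions contains a pointwise upper bound for each member of $\omega^\omega$.

> **(L)** For every ultrafilter $U$ there is a $U$-unbounded $a$ with the following property. If $\Gamma\subseteq\omega^\omega$ has size at most $\aleph_1$ and $g\circ a$ is $U$-unbounded for all $g\in\Gamma$, then some $U$-unbounded $b$ satisfies $b<_Ug\circ a$ for all $g\in\Gamma$.

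**Proposition 4.1.** If $\mathfrak d=\aleph_1$ and (L) holds, then (S) holds.

*Proof.* We show by induction on the generation of $\mathfrak S(D)$ that each member has a base of size at most $\aleph_1$ and satisfies the conclusion of (S) for every ultrafilter. For point filters, use a constant map.

Let $\mathcal F=\lim_n\mathcal F_n$, where each $\mathcal F_n$ has both properties. Let $\{A_{n,\xi}:\xi<\omega_1\}$ be a base of $\mathcal F_n$. For $0<\delta<\omega_1$ fix a surjection $e_\delta:\omega\to\delta$. Let $\mathcal B$ consist of the sequences $B=(B_n)$ of the form
$$B_n=\bigcap_{k\le f(n)}A_{n,e_\delta(k)},$$
where $0<\delta<\omega_1$ and $f$ ranges over a dominating family of size $\aleph_1$. Then $|\mathcal B|\le\aleph_1$. Countably many indices $\xi$ always lie below a single $\delta$, so
$$\text{for each }A\in\mathcal F\text{ there is }B\in\mathcal B\text{ with }B_n\subseteq A\text{ for all large }n. \tag{4}$$
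In particular, the sets $\bigcup_{n\ge k}B_n$ form a base of $\mathcal F$ of size at most $\aleph_1$.

Given $U$, take $a$ from (L). Apply the inductive hypothesis to the nonprincipal ultrafilter $U'=\{A:a^{-1}(A)\in U\}$. This gives maps $\varphi_n:\omega\to D$ with $\varphi_n^{-1}(A)\in U'$ for all $A\in\mathcal F_n$. For $B\in\mathcal B$ define
$$g_B(k)=\min\big(\{n:\varphi_n(k)\notin B_n\}\cup\{k\}\big).$$
Then $g_B$ is $U'$-unbounded, so $g_B\circ a$ is $U$-unbounded. By (L), there is a $U$-unbounded $b$ with $b<_Ug_B\circ a$ for all $B\in\mathcal B$. Put
$$\varphi(m)=\varphi_{b(m)}(a(m)).$$
For each $B\in\mathcal B$ we have $\{m:\varphi(m)\in B_{b(m)}\}\in U$. Since $b$ is $U$-unbounded, (4) gives $\varphi^{-1}(A)\in U$ for every $A\in\mathcal F$. ∎

Call $U$ **coinitial** if for all $U$-unbounded $a$ and $h$ there is $\pi\in\omega^\omega$ such that $\pi\circ a$ is $U$-unbounded and $\pi\circ a\le_Uh$.

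**Observation 4.2.** An ultrafilter that is not coinitial satisfies the conclusion of (L). Indeed, if $a$ and $h$ witness the failure, then $b=h$ works for every $\Gamma$.

It remains to handle coinitial ultrafilters, which we do by forcing.

## 5. The forcing

From now on $p,q,r$ denote conditions, and $q\le p$ means that $q$ is stronger. A poset is *bounding* if every function $\omega\to\omega$ in the extension is bounded pointwise by one in the ground model.

Fix an ultrafilter $U$. A condition of $\mathbb Q_U$ is a pair $p=(a_p,s_p)$, where

- $a_p$ is $U$-unbounded and $a_p(m)\le m$ for all $m$;
- $s_p$ is a function from $\{(m,i):a_p(m)\le i<m\}$ to $\{0,1\}$.

*Row $m$* of $p$ is the pair $(a_p(m),s_p(m,\cdot))$. We put $q\le p$ if

1. $a_q\le a_p$ pointwise and $s_q\supseteq s_p$;
2. whenever $a_p(m)=a_p(m')$, we have $a_q(m)=a_q(m')$, and $s_q(m,i)=s_q(m',i)$ for $a_q(m)\le i<a_p(m)$.

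Thus the first $a_p(m)$ entries of row $m$ are blank, and rows with the same number of blanks must have their blanks filled in identically. This is a partial order of size at most $2^{\aleph_0}$. The following way of extending a condition is immediate from the definition.

> **(E)** Suppose $\pi(k)\le k$ for all $k$, and $\pi\circ a_p$ is $U$-unbounded. Setting $a_q=\pi\circ a_p$ and giving all new entries one fixed value defines a condition $q\le p$.

By (E), any given row is completely filled in on a dense set of conditions. So the union of the $s_p$ over a generic filter is a function $x:\{(m,i):i<m\}\to\{0,1\}$.

Shelah [Sh1] proves that his version of the poset is proper and bounding. We include a direct proof for ours, in which two simultaneous fusion sequences replace his game argument.

Write $q\le_np$ if $q\le p$, the rows with $a_p(m)\le n$ are unchanged, and $a_q(m)\notin[1,n]$ for all other $m$. This relation is transitive.

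**Lemma 5.1.** Given $p$, $n$ and an open dense set $O$, there is $q\le_np$ below which some finite subset of $O$ is predense.

*Proof.* Let $\Sigma$ be the finite set of functions $\sigma:\{(k,i):i<k\le n\}\to\{0,1\}$. For a condition $q$, obtain $q^\sigma\le q$ by completely filling in each row with $a_q(m)\le n$, using the values $\sigma(a_q(m),i)$. If $q'\le_nq$, then $(q')^\sigma\le q^\sigma$.

The set $\{q^\sigma:\sigma\in\Sigma\}$ is predense below $q$. To see this, extend a given $r\le q$ by (E) so that $a_r$ takes no value in $[1,n]$. All rows with $a_q(m)\le n$ are then filled in by $r$. By clause 2 they are filled in according to a single $\sigma$, and $r\le q^\sigma$.

Next, given $q$ and $\sigma$, choose $r\le q^\sigma$ in $O$ such that $a_r$ takes no value in $[1,n]$. Let $q'$ agree with $q$ on the rows with $a_q(m)\le n$, and with $r$ on the other rows. Then $q'$ is a condition, $q'\le_nq$, and $(q')^\sigma=r\in O$.

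Starting from $p$, do this once for each $\sigma\in\Sigma$. The resulting $q\le_np$ has $q^\sigma\in O$ for every $\sigma$. ∎

**Lemma 5.2.** $\mathbb Q_U$ is proper and bounding.

*Proof.* Given $p$ and open dense sets $O_0,O_1,\dots$, we find $q\le p$ below which a finite subset of each $O_n$ is predense.

We build two decreasing sequences $(p^0_j)_j$ and $(p^1_j)_j$, both starting at $p$. Write $a^e_j$ for the first coordinate of $p^e_j$. We maintain that
$$D_j:=\{m:a^0_j(m)>j\}=\{m:a^1_j(m)>j\},\qquad a^0_j=a^1_j\ \text{ on }D_j.$$

At step $j$, let $e\in\{0,1\}$ have the parity of $j$. By Lemma 5.1, choose $p^e_{j+1}\le_jp^e_j$ below which a finite subset of $O_{\lfloor j/2\rfloor}$ is predense. To define $p^{1-e}_{j+1}$, leave the rows of $p^{1-e}_j$ outside $D_j$ unchanged. On $D_j$ put
$$a^{1-e}_{j+1}=\max(a^e_{j+1},\,j+1),$$
and give new entries the value $0$. On $D_j$ this function depends only on $a^e_j=a^{1-e}_j$ and does not exceed it. So this is an extension of type (E). The inductive requirement is preserved, and
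$$a^{1-e}_{j+1}=j+1\quad\text{on }C_j:=D_j\setminus D_{j+1}.$$

The sets $D_j$ decrease and belong to $U$, and $m\notin D_j$ for $j\ge m$. In both sequences, rows outside $D_j$ never change from stage $j$ on. The sets $C_j$ partition $D_0$, so for some $e\in\{0,1\}$,
$$C:=\bigcup\{C_j:j\not\equiv e\ (\mathrm{mod}\ 2)\}\in U.$$

Let $q$ be the row-by-row limit of $(p^e_j)_j$. Then $a_q=j+1$ on each $C_j$ with $j\not\equiv e$. Hence $a_q>j$ on $C\cap D_j$ for every $j$. So $a_q$ is $U$-unbounded and $q$ is a condition. The definition of the order involves only two rows at a time, so $q\le p^e_j$ for all $j$. Every $O_n$ was treated in this sequence, so $q$ is as required.

Taking $O_n$ to be the set of conditions deciding $\dot f(n)$ proves bounding. For properness, let $N$ be a countable elementary submodel of a large $H(\theta)$ containing $U$ and $p$, and let $(O_n)$ list the open dense sets in $N$. Each finite step can be carried out in $N$. The finite predense sets are then subsets of $N$, so $q$ is $N$-generic. ∎

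The next lemma is the main step. Its use of an interval partition comes from Shelah's argument for destroying P-points [Sh3, VI.4].

**Lemma 5.3.** Suppose $U$ is coinitial in the ground model $V$, and $\mathbb Q_U*\dot{\mathbb R}$ is bounding. In the extension by $\mathbb Q_U*\dot{\mathbb R}$, for every ultrafilter $W\supseteq U$ there is a $W$-unbounded $b$ such that $b<_Wh$ for all $U$-unbounded $h\in V$.

*Proof.* In the extension, define
$$y(i)=\lim_{m\to W}x(m,i),\qquad b(m)=\min\big(\{i<m:x(m,i)\ne y(i)\}\cup\{m\}\big).$$
Then $b$ is $W$-unbounded. Fix a $U$-unbounded $h\in V$ and a condition $(p,\dot r)$ forcing that $\dot W$ is an ultrafilter extending $U$. It suffices to find a stronger condition forcing $\dot b<_{\dot W}h$.

The sequence $y$ takes some value infinitely often. Apply bounding to the function giving the next occurrence of that value. After strengthening $(p,\dot r)$, we obtain $\epsilon\in\{0,1\}$ and a sequence $0=n_0<n_1<\cdots$ in $V$ such that
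$$(p,\dot r)\Vdash\ \dot y\text{ takes the value }\epsilon\text{ in every interval }[n_l,n_{l+1}).$$

Since $U$ is coinitial, there is $\pi\in V$ such that $c=\pi\circ a_p$ is $U$-unbounded and $c\le_Uh$. Replacing $\pi(k)$ by $\min(\pi(k),k)$, we may assume $c\le a_p$. Define
$$a_q(m)=\begin{cases}0,&c(m)<n_1,\\ n_l,&n_{l+1}\le c(m)<n_{l+2},\end{cases}$$
and give all new entries the value $1-\epsilon$. By (E), this defines $q\le p$.

The set $\{m:n_1\le c(m)\le h(m)\}$ belongs to $U$. Take $m$ in this set, and let $n_{l+1}\le c(m)<n_{l+2}$. Then $[n_l,n_{l+1})\subseteq[a_q(m),a_p(m))$, so $q$ forces $x(m,i)=1-\epsilon$ throughout $[n_l,n_{l+1})$. Therefore
$$(q,\dot r)\Vdash\ \dot b(m)<n_{l+1}\le h(m).$$
Hence $(q,\dot r)$ forces $\dot b<_{\dot W}h$. ∎

## 6. The model

Start with a model $V$ of GCH and $\diamondsuit(\{\alpha<\omega_2:\operatorname{cf}\alpha=\omega_1\})$, such as the constructible universe. Fix sets $Z_\alpha\subseteq\alpha\times\alpha$ such that, for every $Z\subseteq\omega_2\times\omega_2$, stationarily many $\alpha$ of cofinality $\omega_1$ satisfy $Z\cap(\alpha\times\alpha)=Z_\alpha$.

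We use the following standard facts [Sh3, Ab]. Let $(\mathbb P_\alpha)_{\alpha\le\omega_2}$ be a countable support iteration, over a model of CH, of proper bounding posets of size at most the continuum. Let $G$ be $\mathbb P_{\omega_2}$-generic, with restrictions $G_\alpha$.

- $\mathbb P_{\omega_2}$ is proper, bounding and $\aleph_2$-cc. So it preserves cardinals and stationary subsets of $\omega_2$.
- For $\alpha<\omega_2$, the poset $\mathbb P_\alpha$ has a dense subset of size at most $\aleph_1$ and forces CH.
- If $\alpha\le\omega_2$ has uncountable cofinality, every real of $V[G_\alpha]$ lies in some $V[G_\beta]$ with $\beta<\alpha$.

**The iteration.** Once $\mathbb P_\beta$ is defined, use the indices in $[\omega_1\cdot\beta,\ \omega_1\cdot(\beta+1))$ for two lists: conditions $p_\eta$ forming a dense subset of $\mathbb P_\beta$, and names $\dot A_\xi$ forced to enumerate all subsets of $\omega$ in $V[G_\beta]$. At a stage $\alpha$ of cofinality $\omega_1$, put
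$$U_\alpha=\{\dot A_\xi[G_\alpha]:(\xi,\eta)\in Z_\alpha\text{ for some }\eta\text{ with }p_\eta\in G_\alpha\}.$$
If $U_\alpha$ is an ultrafilter in $V[G_\alpha]$, force with $\mathbb Q_{U_\alpha}$. In all other cases, force trivially. By Lemma 5.2 the facts above apply. In particular, $V[G]$ satisfies $\mathfrak d=\aleph_1$ and $2^{\aleph_0}\le\aleph_2$.

**Lemma 6.1.** For every ultrafilter $W\in V[G]$, stationarily many $\alpha$ of cofinality $\omega_1$ satisfy $U_\alpha=W\cap V[G_\alpha]$.

*Proof.* Choose a name $\dot W$ for $W$, and in $V$ let $Z=\{(\xi,\eta):p_\eta\Vdash\dot A_\xi\in\dot W\}$. The $p_\eta$ are dense in $\mathbb P_{\omega_2}$. So for each $\xi$ with $\dot A_\xi[G]\in W$ there is $\eta(\xi)$ with $(\xi,\eta(\xi))\in Z$ and $p_{\eta(\xi)}\in G$. In $V[G]$, the ordinals $\alpha=\omega_1\cdot\alpha$ closed under $\xi\mapsto\eta(\xi)$ form a club in $\omega_2$. Stationarily many of them have cofinality $\omega_1$ and satisfy $Z_\alpha=Z\cap(\alpha\times\alpha)$. For such $\alpha$, the names $\dot A_\xi$ with $\xi<\alpha$ enumerate the subsets of $\omega$ in $V[G_\alpha]$, and the equality follows. ∎

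**Proposition 6.2.** (L) holds in $V[G]$.

*Proof.* Let $W$ be an ultrafilter in $V[G]$. By Observation 4.2 we may assume that $W$ is coinitial. We verify (L) with $a$ the identity. Let $\Gamma$ be a family of at most $\aleph_1$ many $W$-unbounded functions.

Each $V[G_\beta]$ with $\beta<\omega_2$ has only $\aleph_1$ reals. Hence there is a club of $\alpha<\omega_2$ such that

- $\Gamma\subseteq V[G_\alpha]$;
- for each $\beta<\alpha$, every pair of $W$-unbounded functions in $V[G_\beta]$ has a witness $\pi$ to coinitiality in $V[G_\alpha]$.

By Lemma 6.1, choose $\alpha$ in this club, of cofinality $\omega_1$, with $U_\alpha=W\cap V[G_\alpha]$. Then $U_\alpha$ is an ultrafilter in $V[G_\alpha]$. It is coinitial there, because every real of $V[G_\alpha]$ appears at an earlier stage.

The remainder of the iteration over $V[G_\alpha]$ has the form $\mathbb Q_{U_\alpha}*\dot{\mathbb R}$. It is bounding, since the whole iteration is bounding over $V$. Lemma 5.3 gives a $W$-unbounded $b$ with $b<_Wh$ for every $U_\alpha$-unbounded $h\in V[G_\alpha]$. This includes every $h\in\Gamma$. ∎

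**Proof of Theorem A.** By Propositions 6.2 and 4.1, (S) holds in $V[G]$. Section 3 gives (1)–(3) for every ultrafilter. CH fails in $V[G]$, since by [FPS] it would give an ultrafilter with $F_U(B(H))=\mathbb C$. Therefore $2^{\aleph_0}=\aleph_2$. ∎
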